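# L-BFGS has polynomial complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known worst-case guarantees for limited-memory BFGS are exponential in the memory $m$: on functions with condition number $\kappa$ they allow $\kappa^{\Theta(m)}\log(1/\varepsilon)$ iterations. We prove that the unmodified method, with any Wolfe line search, needs only $O(m\kappa^{3/2}\log(1/\varepsilon))$ iterations in any dimension. If the usual scaling factor is averaged over the stored pairs, the bound is $O(m\kappa\log(1/\varepsilon))$. A lower bound shows that this dependence on $\kappa$ and $\varepsilon$ is optimal for every fixed memory. We also prove that the unmodified method converges on smooth convex functions with bounded level sets, which extends Powell's 1976 theorem from BFGS to L-BFGS. Finally, online L-BFGS with an explicit step length has polynomial sample complexity. The upper bounds rest on one inequality, which bounds the cost of discarding a curvature pair.

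## 1. Introduction

### 1.1 The method

Let $\mathcal F_{\mu,L}$ be the class of $\mu$-strongly convex functions on $\mathbb R^n$ with $L$-Lipschitz gradient, and let $\kappa=L/\mu$. The case $\mu=0$ means plain convexity. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm.

Given pairs $(s_k,y_k)$ with $s_k^Ty_k>0$, define

$$
\lambda_k=\frac{|y_k|^2}{s_k^Ty_k},\qquad P_k=I-\frac{s_ky_k^T}{s_k^Ty_k},\qquad \Phi_k(H)=P_kHP_k^T+\frac{s_ks_k^T}{s_k^Ty_k}.
$$

The map $\Phi_k$ is the inverse BFGS update, and it preserves positive definiteness. For $\theta>0$ and $i\le k$, put

$$
H_{i,k}(\theta)=\Phi_{k-1}\circ\dots\circ\Phi_i(I/\theta),\qquad B_{i,k}(\theta)=H_{i,k}(\theta)^{-1},
$$

so that $B_{k,k}(\theta)=\theta I$. Fix a memory $m\ge1$ and write $i_k=\max(0,k-m)$ and $B_k(\theta)=B_{i_k,k}(\theta)$.

L-BFGS [8, 13] is the iteration

$$
x_{k+1}=x_k+s_k,\qquad s_k=-t_kB_k(\theta_k)^{-1}g_k,\qquad g_k=\nabla f(x_k),\qquad y_k=g_{k+1}-g_k .
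$$

It stops if $g_k=0$. The step length $t_k>0$ may be any number satisfying the Wolfe conditions

$$
f(x_{k+1})\le f(x_k)+c_1g_k^Ts_k,\qquad g_{k+1}^Ts_k\ge c_2\,g_k^Ts_k,
$$

where $c_1>0$ and $0\le c_2<1$. We write $c=c_1(1-c_2)$ and $\Delta_k=f(x_k)-\min f$.

We consider three scaling rules for $k\ge1$.

- **(S) Standard:** $\theta_k=\lambda_{k-1}$. This is the textbook rule [14], also used in [9].
- **(A) Averaged:** $\theta_k$ is the mean of $\lambda_{i_k},\dots,\lambda_{k-1}$. Like (S), this needs no knowledge of $f$. For $m=1$ it equals (S).
- **(F) Fixed:** $\theta_k=L$.

The first direction is $-g_0$ whatever $\theta_0$ is, so the analysis may choose $\theta_0$ freely.

### 1.2 Previous results

Liu and Nocedal [8] proved in 1989 that L-BFGS converges linearly on strongly convex functions. They bounded the condition number of every matrix $B_k$. Mokhtari and Ribeiro [9] carried this approach to the online L-BFGS method of Schraudolph, Yu and Günter [17], with the explicit condition number bound $[(n+m)\kappa]^{n+m}$. The analyses in [2, 10] use the same approach.

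Zhao, Haskell and Tan [19] removed the dimension and obtained a condition number of about $(m+1)\kappa^{m+1}$. With a Wolfe line search this gives $O(m\kappa^{m+2}\log(1/\varepsilon))$ iterations, the best general guarantee we know of. For the common choice $m=10$ it is of order $\kappa^{12}$, against $\kappa$ for gradient descent. Without strong convexity, we know of no convergence theorem for standard L-BFGS on general smooth convex functions.

Full BFGS is much better understood. Powell [15] proved convergence on smooth convex functions with bounded level sets. Global rates were obtained by Rodomanov [16] and by Jin, Jiang and Mokhtari [7], who prove $O(\kappa\log(1/\varepsilon))$ for $B_0=LI$. Ding, Jin, Yang and Zhou [6] prove an $O(1/N)$ rate for convex functions. These proofs follow the trace and determinant of one matrix through the whole run, as in [3, 15]. They do not apply directly when pairs are discarded.

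With $m=1$ and exact line search, L-BFGS is the Polak–Ribière–Polyak conjugate gradient method. Bounds and slow examples for nonlinear conjugate gradients appear in [4, 11]. L-BFGS can fail on nonconvex functions [5] and on nonsmooth convex functions [1].

### 1.3 New results

**Theorem 1 (polynomial complexity).** Let $f\in\mathcal F_{\mu,L}$ with $\mu>0$. For every dimension, memory, starting point and $N\ge1$,

$$
\Delta_N\le \exp\Big(-\frac{c\,N}{(m+1)\,\kappa^{\gamma}}\Big)\,\Delta_0 .
$$

Here $\gamma=3/2$ under (S), $\gamma=1$ under (A) or (F), and $\gamma=2$ for arbitrary scalings $\theta_k\in[\mu,L]$.

**Theorem 2 (Powell's theorem for L-BFGS).** Let $f\in\mathcal F_{0,L}$, and suppose that $\{x:f(x)\le f(x_0)\}$ has finite diameter $D$. Then

$$
\Delta_N\le \frac{LD^2}{1-c_2}\Big(\frac{16(m+1)^2}{c_1N}\Big)^{1/3}\ \text{ under (S)},\qquad
\Delta_N\le\frac{2(m+1)LD^2}{cN}\ \text{ under (A) or (F)}.
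$$

**Theorem 3 (lower bound).** Let $C=6\cdot10^7$, $m\ge 1$, $\kappa\ge20Cm^2$ and $N\ge1$. There are a dimension $n$, a function $f\in\mathcal F_{\mu,L}$ with $L/\mu=\kappa$, and a point $x_0$ such that L-BFGS with exact line search and any scaling rule satisfies

$$
\Delta_N\ge\frac1{30}\exp\Big(-\frac{3CmN}{\kappa}\Big)\Delta_0 .
$$

Its first $N$ steps satisfy the Wolfe conditions for all $c_1\le10^{-3}$ and $c_2\in[0,1)$.

Fix the memory and take Wolfe parameters such as the usual $c_1=10^{-4}$, $c_2=0.9$. Theorems 1 and 3 show that, for large $\kappa$ and small $\varepsilon$, the worst-case number of iterations needed to reach $\Delta_N\le\varepsilon\Delta_0$ under (A) or (F) is

$$
\Theta\big(\kappa\log(1/\varepsilon)\big).
$$

This is the order of gradient descent. No fixed memory and no scaling rule achieves the accelerated order $\sqrt\kappa$.

For the online problem of [9], let $F(x)=\mathbb E f(x,\xi)$, where every $f(\cdot,\xi)$ lies in $\mathcal F_{\mu,L}$ with $\mu>0$. Let $x^*$ minimize $F$, and assume $\sigma^2=\mathbb E|\nabla f(x^*,\xi)|^2<\infty$. At step $k$, let $\hat f_k$ be the average of $b$ fresh independent sample functions. As in [9, 17], use scaling (S) and

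$$
g_k=\nabla\hat f_k(x_k),\qquad d_k=B_k(\theta_k)^{-1}g_k,\qquad x_{k+1}=x_k-t_kd_k,\qquad y_k=\nabla\hat f_k(x_{k+1})-g_k .
$$

In place of their predetermined step lengths we take

$$
t_k=\frac{g_k^Td_k}{L|d_k|^2}.
$$

If $g_k=0$, we do not move, and we store $(s_k,y_k)=(s,Ls)$ for a fixed $s\ne0$.

**Theorem 4 (online L-BFGS).** Let $T=8(m+1)\kappa^{5/2}\log(2m+2)$ and $b\ge24T$. With $\Delta_k=F(x_k)-F(x^*)$,

$$
\mathbb E\Delta_N\le2e^{-N/(2T)}\Delta_0+\frac{6T\sigma^2}{Lb}.
$$

Hence $O\big(T^2(1+\frac{\sigma^2}{L\varepsilon})\log\frac{4\Delta_0}{\varepsilon}\big)$ samples suffice for $\mathbb E\Delta_N\le\varepsilon\le\Delta_0$.

The constant in [9] is exponential in both $n$ and $m$. The bound here is dimension-free and polynomial, and it needs no bound on the stochastic gradients away from $x^*$.

### 1.4 Why uniform eigenvalue bounds cannot give these results

An individual L-BFGS matrix can be exponentially large. Let $e_0,\dots,e_m$ be orthonormal and $K>1$. For $j=1,\dots,m$, let $A_j$ act as

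$$
\begin{pmatrix}1&K\\K&1+2K^2\end{pmatrix}
$$

on the ordered basis $(e_j,e_{j-1})$, and as the identity on the orthogonal complement. Its eigenvalues lie in $[1/2,\,2+2K^2]$, so we may take $\kappa=4(1+K^2)$.

Store the pairs $(e_j,A_je_j)$ in order. The matrix $P^T$ of the $j$th pair sends $e_j$ to $-Ke_{j-1}$. Under (S), the resulting inverse matrix $H$ therefore satisfies

$$
e_m^THe_m\ge K^{2m}/(1+K^2).
$$

Online L-BFGS generates multiples of these pairs if its successive samples have Hessians $A_j$ and current gradients $e_j$. A predetermined step length can then produce an exponentially long step.

Our proof allows such iterations and shows that the other iterations compensate for them.

## 2. The cost of discarding a pair

In this section the pairs are arbitrary, subject only to $s_k^Ty_k>0$. We use the standard formulas [14, Ch. 6] for one BFGS update $B\mapsto B_+$:

$$
B_+=B-\frac{Bss^TB}{s^TBs}+\frac{yy^T}{s^Ty},\qquad \det B_+=\frac{s^Ty}{s^TBs}\det B. \tag{1}
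$$

The first formula gives

$$
\|B_{i,k}(\theta)\|\le\theta+\lambda_i+\dots+\lambda_{k-1}. \tag{2}
$$

Any composition of the maps $\Phi_j$ has the form

$$
X\mapsto WXW^T+U,\qquad U\succeq0, \tag{3}
$$

where $W$ and $U$ depend only on the pairs. It follows that $H_{i,k}(\theta')\preceq\max(1,\theta/\theta')H_{i,k}(\theta)$, that is,

$$
B_{i,k}(\theta')\succeq\min(1,\theta'/\theta)\,B_{i,k}(\theta). \tag{4}
$$

The key fact is that deleting the oldest pair lowers the determinant by a factor bounded in terms of that pair alone. The later pairs do not amplify the loss.

**Lemma 5.** For $i<k$ and $\theta>0$,

$$
\det B_{i+1,k}(\theta)\ge\frac{\theta}{\theta+\lambda_i}\det B_{i,k}(\theta).
$$

*Proof.* Put $e=y_i/|y_i|$ and $\tau=\lambda_i/(\theta+\lambda_i)<1$. By (1), $B_{i,i+1}(\theta)\preceq\theta I+\lambda_iee^T$. Inverting gives

$$
H_{i,i+1}(\theta)\succeq(I-\tau ee^T)/\theta .
$$

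Write $\Phi_{k-1}\circ\dots\circ\Phi_{i+1}$ in the form (3), and set

$$
H=H_{i+1,k}(\theta)=WW^T/\theta+U,\qquad w=We/\sqrt\theta .
$$

The map (3) preserves the semidefinite order, so $H_{i,k}(\theta)\succeq H-\tau ww^T$.

We also have $ww^T\preceq WW^T/\theta\preceq H$. Hence $H-\tau ww^T\succ0$ and $w^TH^{-1}w\le1$. Therefore

$$
\det H_{i,k}(\theta)\ge(1-\tau\,w^TH^{-1}w)\det H\ge(1-\tau)\det H .
$$

Taking reciprocals proves the lemma. ∎

Define the ratio of predicted to observed curvature along step $k$:

$$
z_k(\theta)=\frac{s_k^TB_k(\theta)s_k}{s_k^Ty_k}.
$$

**Proposition 6.** For every $\theta>0$ and $0\le a<N$,

$$
\prod_{k=a}^{N-1}z_k(\theta)\ge\frac{\det B_a(\theta)}{\theta^n}\prod_{j=i_a}^{N-1}\frac{\theta}{\theta+\lambda_j}. \tag{5}
$$

In particular, for every dimension and memory,

$$
\prod_{k=0}^{N-1}z_k(\theta)\ge\prod_{k=0}^{N-1}\frac{\theta}{\theta+\lambda_k}. \tag{6}
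$$

*Proof.* Start with the stored pairs $i_a,\dots,a-1$. For $k=a,\dots,N-1$, append pair $k$, and then delete the oldest pair if more than $m$ are stored. At the end, delete all remaining pairs, oldest first.

Follow the determinant of the matrix $B$ built from $\theta I$ and the stored pairs. It starts at $\det B_a(\theta)$ and ends at $\theta^n$. By (1), appending pair $k$ divides it by $z_k(\theta)$. By Lemma 5, deleting pair $j$ multiplies it by at least $\theta/(\theta+\lambda_j)$. Each of the pairs $i_a,\dots,N-1$ is deleted exactly once. This gives (5), and the case $a=0$ is (6). ∎

## 3. Proofs of Theorems 1 and 2

We convert (6) into progress by the arithmetic–geometric mean inequality, as is done for full BFGS in [6, 7]. Write $\operatorname{GM}$ for the geometric mean over $k=0,\dots,N-1$.

If $B\succ0$ and $Bs$ is a nonzero multiple of $g$, then

$$
\frac{(g^Ts)^2}{|g|^2}=\frac{(s^TBs)^2}{|Bs|^2}\ge\frac{s^TBs}{\|B\|}. \tag{7}
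$$

Put

$$
\pi_k=-g_k^Ts_k>0,\qquad \rho_k=\frac{\pi_k^2}{|g_k|^2\,s_k^Ty_k},\qquad \Lambda_k=\sum_{j=i_k}^{k-1}\lambda_j .
$$

The second Wolfe condition gives $s_k^Ty_k\ge(1-c_2)\pi_k$. Together with the first condition, this yields

$$
\pi_k\ge(1-c_2)\rho_k|g_k|^2,\qquad \Delta_k-\Delta_{k+1}\ge c_1\pi_k\ge c\,\rho_k|g_k|^2. \tag{8}
$$

Strong convexity, Cauchy–Schwarz and cocoercivity of the gradient [12, Thm. 2.1.5] give

$$
\mu\le\frac{s_k^Ty_k}{|s_k|^2}\le\lambda_k\le L. \tag{9}
$$

Let $\theta>0$ be any reference value. It appears only in the analysis. By (7), (2) and (4),

$$
\rho_k\ge\frac{z_k(\theta_k)}{\theta_k+\Lambda_k}\ge\frac{\min(1,\theta_k/\theta)}{\theta_k+\Lambda_k}\,z_k(\theta).
$$

Multiplying these inequalities and using (6), we obtain

$$
\operatorname{GM}(\rho_k)\ge\operatorname{GM}\left(\frac{\min(\theta,\theta_k)}{(\theta+\lambda_k)(\theta_k+\Lambda_k)}\right). \tag{10}
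$$

Under (A) or (F), take $\theta=\theta_0=L$. Then $\theta_k\le L$ and $\Lambda_k\le m\theta_k$, so

$$
\operatorname{GM}(\rho_k)\ge\frac1{2(m+1)L}. \tag{11}
$$

Under (S), take $\theta_0=\lambda_{N-1}$. Then $\theta_0,\dots,\theta_{N-1}$ is a permutation of $\lambda_0,\dots,\lambda_{N-1}$, and $\theta_k+\Lambda_k\le(m+1)L$. Since $\theta+\lambda_k\le 2\max(\theta,\lambda_k)$, (10) gives

$$
\operatorname{GM}\Big(\rho_k\max\Big\{\frac{\lambda_k}\theta,\frac\theta{\lambda_k}\Big\}\Big)\ge\frac1{2(m+1)L}\qquad\text{for every }\theta>0. \tag{12}
$$

**Proof of Theorem 1.** In each case we have

$$
\operatorname{GM}(\rho_k)\ge\frac1{2(m+1)L\kappa^{\gamma-1}} .
$$

For (A) and (F) this is (11). For (S), use (12) with $\theta=\sqrt{\mu L}$; by (9) the maximum is at most $\sqrt\kappa$. For arbitrary $\theta_k\in[\mu,L]$, use (10) with $\theta=\theta_0=L$.

Since $|g_k|^2\ge2\mu\Delta_k$, (8) gives $\Delta_{k+1}\le e^{-2c\mu\rho_k}\Delta_k$. The theorem follows from $\sum_{k<N}\rho_k\ge N\operatorname{GM}(\rho_k)$. ∎

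*Remark.* Theorem 1 also covers exact line search. If $g_{k+1}^Ts_k=0$, the decrease in $f$ is at least $|y_k|^2/(2L)$ and at least $\mu|s_k|^2/2$. Taking the geometric mean, it is at least $\pi_k/(2\sqrt\kappa)$. So the theorem applies with $c_1=1/(2\sqrt\kappa)$ and $c_2=0$.

**Proof of Theorem 2.** We may assume $\Delta_N>0$. All iterates and minimizers lie in the initial level set. Hence $|s_k|\le D$ and, by convexity, $|g_k|\ge\Delta_k/D$. Also

$$
\sum_{k<N}\frac{\Delta_k-\Delta_{k+1}}{\Delta_k^2}\le\sum_{k<N}\Big(\frac1{\Delta_{k+1}}-\frac1{\Delta_k}\Big)\le\frac1{\Delta_N}. \tag{13}
$$

By (8), the left side is at least $cD^{-2}\sum_{k<N}\rho_k$. With (11), this proves the claim for (A) and (F).

For (S), the difficulty is that $\lambda_k$ may be arbitrarily small. Put $\ell_k=(1-c_2)\pi_k/D^2$. Then $\ell_k\le s_k^Ty_k/|s_k|^2\le\lambda_k\le L$, so the maximum in (12) is at most $L/\theta+\theta/\ell_k$. From (8),

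$$
\rho_k\le\frac{D^4\ell_k}{(1-c_2)^2\Delta_k^2},\qquad \ell_k\le\frac{1-c_2}{c_1D^2}(\Delta_k-\Delta_{k+1}).
$$

Insert the first bound in (12) and pass to the arithmetic mean. Then use the second bound and (13):

$$
\frac{(1-c_2)^2}{2(m+1)LD^4}\le\frac1N\sum_{k<N}\frac{L\ell_k/\theta+\theta}{\Delta_k^2}\le\frac{(1-c_2)L}{c_1D^2N\Delta_N\,\theta}+\frac\theta{\Delta_N^2}.
$$

This holds for every $\theta>0$. Minimizing over $\theta$ and squaring gives

$$
\frac{(1-c_2)^4}{4(m+1)^2L^2D^8}\le\frac{4(1-c_2)L}{c_1D^2N\Delta_N^3},
$$

which rearranges to the claim. ∎

## 4. Proof of Theorem 4

Proposition 6 does not require the pairs to come from a single function. It therefore holds on every sample path, as does (9). Take $\theta_0=L$ and define

$$
\omega_k=\frac{s_k^TB_k(\theta_k)s_k}{|s_k|^2\,\|B_k(\theta_k)\|}\in(0,1],\qquad \zeta_k=g_k-\nabla F(x_k).
$$

**Step 1: one iteration.** Let $\Pi_k$ be the orthogonal projection onto the span of $s_k$. The step rule says that $x_{k+1}=x_k-\Pi_kg_k/L$. By smoothness of $F$,

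$$
\Delta_{k+1}\le\Delta_k-\frac{|\Pi_kg_k|^2}{2L}+\frac{\zeta_k^T\Pi_kg_k}L\le\Delta_k-\frac{|\Pi_kg_k|^2}{4L}+\frac{|\zeta_k|^2}L .
$$

By (7), $|\Pi_kg_k|^2\ge\omega_k|g_k|^2$; this is trivial if $g_k=0$. Moreover,

$$
|g_k|^2\ge\tfrac12|\nabla F(x_k)|^2-|\zeta_k|^2\ge\mu\Delta_k-|\zeta_k|^2 .
$$

Hence

$$
\Delta_{k+1}\le\Big(1-\frac{\omega_k}{4\kappa}\Big)\Delta_k+\frac{5|\zeta_k|^2}{4L}. \tag{14}
$$

**Step 2: contraction on every interval.** Put $\theta=\sqrt{\mu L}$ and $Q=2(m+1)\kappa^{3/2}$. By (2), (4) and (9),

$$
\omega_k\ge\frac{\min(1,\theta_k/\theta)}{(m+1)\kappa}\,z_k(\theta).
$$

For $a<N$, (5) now gives

$$
\prod_{k=a}^{N-1}\omega_k\ge\left[\frac{\det B_a(\theta)}{\theta^n}\prod_{j=i_a}^{a-1}\frac\theta{\theta+\lambda_j}\right]\prod_{k=a}^{N-1}\frac{\min(\theta,\theta_k)}{(m+1)\kappa\,(\theta+\lambda_k)} .
$$

Each of the at most $m$ updates forming $B_a(\theta)$ multiplies the determinant by at least $1/(m\kappa)$, by (1), (2) and (9). Each factor $\theta/(\theta+\lambda_j)$ is at least $1/(2\sqrt\kappa)$. So the bracket is at least $Q^{-m}$.

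In the last product, $\theta_k=\lambda_{k-1}$ for $k>a$, and $\min(\theta,\theta_a)\ge\kappa^{-1/2}\min(\theta,\lambda_{N-1})$. Also $\min(\theta,\lambda_k)/(\theta+\lambda_k)\ge1/(2\sqrt\kappa)$. So that product is at least $\kappa^{-1/2}Q^{-(N-a)}$. Altogether,

$$
\prod_{k=a}^{N-1}(Q\omega_k)\ge Q^{-(m+1)} .
$$

We have $T=4\kappa Q\log(2m+2)\ge4\kappa Q$ and $\log Q\le\kappa^{3/2}\log(2m+2)$. Using $x\ge1+\log x$, we get

$$
\sum_{k=a}^{N-1}\frac{\omega_k}{4\kappa}\ge\frac1T\sum_{k=a}^{N-1}Q\omega_k\ge\frac{N-a-(m+1)\log Q}T\ge\frac{N-a}T-\frac18. \tag{15}
$$

**Step 3: expectations.** Unroll (14), apply (15), and use $\frac54e^{1/8}<\frac32$. On every sample path, $\Delta_k\le Z_k$ for all $k$, where

$$
Z_0=2\Delta_0,\qquad Z_{k+1}=e^{-1/T}Z_k+\frac{3|\zeta_k|^2}{2L}.
$$

Convexity and smoothness of the sample functions [12, Thm. 2.1.5] give

$$
\mathbb E|\nabla f(x,\xi)-\nabla f(x^*,\xi)|^2\le2L\,(F(x)-F(x^*)).
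$$

So, conditionally on the past, $|\zeta_k|^2$ has mean at most $(4L\Delta_k+2\sigma^2)/b$. Since $e^{-1/T}\le1-\frac3{4T}$ and $b\ge24T$,

$$
\mathbb EZ_{k+1}\le\Big(e^{-1/T}+\frac6b\Big)\mathbb EZ_k+\frac{3\sigma^2}{Lb}\le\Big(1-\frac1{2T}\Big)\mathbb EZ_k+\frac{3\sigma^2}{Lb}.
$$

Iterating proves the bound on $\mathbb E\Delta_N$. For the sample count, take $N=\lceil2T\log(4\Delta_0/\varepsilon)\rceil$ and $b=\lceil\max\{24T,\,12T\sigma^2/(L\varepsilon)\}\rceil$. ∎

## 5. Proof of Theorem 3

We prescribe a trajectory and then interpolate it by a function. Locally, the trajectory is a classical conjugate gradient run with orthogonal gradients. Once every $m+2$ steps, a correlation between gradients makes L-BFGS cancel its accumulated momentum. A small correlation between distant gradients makes the data consistent with convexity.

For triples $(x_k,g_k,f_k)$, put $E(k,h)=f_k-f_h-g_h^T(x_k-x_h)$. We use the following theorem of Taylor, Hendrickx and Glineur [18, Thm. 4]. For $0\le\mu<L$, a finite family of triples has an interpolant $f\in\mathcal F_{\mu,L}$ with $f(x_k)=f_k$ and $\nabla f(x_k)=g_k$ if and only if, for all $h,k$,

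$$
E(k,h)\ge\frac{\frac1L|g_k-g_h|^2+\mu|x_k-x_h|^2-\frac{2\mu}L(g_k-g_h)^T(x_k-x_h)}{2(1-\mu/L)} .
$$

The inner product on the right equals $E(k,h)+E(h,k)$. So when $\mu\le L/2$, it is enough that

$$
E(k,h)\ge\tfrac1L|g_k-g_h|^2+\mu|x_k-x_h|^2\qquad\text{for all }h,k. \tag{16}
$$

### 5.1 Construction

Set

$$
r=1-\frac{Cm}\kappa,\qquad p=m+2,\qquad\eta=\frac1{100m},\qquad\nu=\frac1{500}.
$$

Then $1-r\le1/(20m)$, so $r^{2m}\ge0.9$. Choose $M>N$ with $r^{2(M-N)}\le1/2$.

Call the integers $j=p-1,\,2p-1,\,\dots$ *anchors*. In this section $j$ always denotes an anchor. The triples $\{j-1,j,j+m\}$ are pairwise disjoint. Put $w_i=4$ if $i$ is an anchor, and $w_i=1$ otherwise.

Let $G^0$ be the symmetric matrix with diagonal $(w_i)$ whose only nonzero entries above the diagonal are

$$
G^0_{j,\,j+m}=r^m,\qquad G^0_{j-1,\,j+m}=-r^{m-1}/4 .
$$

Restrict all indices to $0,\dots,M$, and put

$$
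G_{hi}=G^0_{hi}+\eta\,[\,|h-i|>3m\,],
$$

where $[\cdot]$ denotes an indicator.

We have $G^0\succeq I/2$, because on each triple the Schur complement in $G^0-I/2$ is at least $\frac12-\frac18-\frac27>0$. The matrix $G-G^0$ is $\eta$ times the all-ones matrix, minus a band matrix of norm at most $(6m+1)\eta\le0.07$. Hence $G\succ0$, and $G$ is the Gram matrix of some vectors $v_0,\dots,v_M\in\mathbb R^{M+1}$.

Let $I_l=\{j+1,\dots,l\}$, where $j$ is the largest anchor with $j+m\le l$. If there is no such anchor, let $I_l=\{0,\dots,l\}$. Then $I_l\subseteq[l-2m,l]$, and $I_l$ has at least $m$ elements when $l\ge m$. Define

$$
g_l=r^lv_l,\qquad u_l=\sum_{i\in I_l}\frac{g_i}{|g_i|^2},\qquad\nu_l=\max\Big\{\nu,\ \eta\sum_{i\in I_l}\frac{r^{l-i}}{w_i}\Big\}.
$$

Starting from $x_0=0$ and $f_0=0$, define

$$
x_{l+1}=x_l-r^{2l}u_l,\qquad f_{l+1}=f_l-\tfrac{1+r}2\,r^{2l}\nu_l .
$$

We have $\nu\le\nu_l\le0.03$. For $l\ge m$, the second entry of the maximum is at least $0.9m\eta/4>\nu$, so it equals $\nu_l$.

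### 5.2 Inner products

Write $g_h^Tu_l=a_{hl}+r^{h-l}b_{hl}$, where

$$
a_{hl}=\sum_{i\in I_l}\frac{r^{h-i}G^0_{hi}}{w_i},\qquad b_{hl}=\eta\sum_{i\in I_l,\ |i-h|>3m}\frac{r^{l-i}}{w_i}.
$$

Since $I_l\subseteq[l-2m,l]$,

$$
0\le b_{hl}\le\nu_l,\qquad b_{hl}=0\ \text{ if }|h-l|\le m,\qquad b_{hl}=\nu_l\ \text{ if }l>h+5m. \tag{17}
$$

From the definition of $G^0$,

$$
a_{hl}=[h\in I_l]+\begin{cases}
-\frac1{4r^2}\,[j+m\in I_l]&\text{if }h=j-1,\\
[j+m\in I_l]&\text{if }h=j,\\
\frac{r^{2m}}4\big([j\in I_l]-[j-1\in I_l]\big)&\text{if }h=j+m,\\
0&\text{otherwise.}\end{cases}
$$

The index $j-1$ lies in $I_l$ exactly when $j-1\le l<j+m$. The index $j$ lies in $I_l$ exactly when $j\le l<j+m$. The index $j+m$ lies in $I_l$ exactly when $j+m\le l<j+m+p$. Also, $h\le l\le h+m$ implies $h\in I_l$, unless $(h,l)=(j,j+m)$. Consequently:

- **(a)** $a_{hl}=1$ for $h\le l\le h+m$.
- **(b)** $a_{hl}\le0$ for $l<h$, with equality for $h-m\le l<h$.
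- **(c)** For each $h$, we have $a_{hl}\ge0$ for all $l>h+m$, except for at most $p$ values of $l$, at which $a_{hl}=-1/(4r^2)$.

With (17), this gives

$$
g_h^Tu_l=1\quad(h\le l\le h+m),\qquad g_h^Tu_l=0\quad(h-m\le l<h). \tag{18}
$$

No set $I_l$ contains $j+m$ together with $j$ or $j-1$. So the vectors $g_i$ with $i\in I_l$ are mutually orthogonal, and

$$
|u_l|^2\le3m\,r^{-2l}. \tag{19}
$$

### 5.3 The data can be interpolated

Let $h<k$ and $\delta=r^h-r^k$. With sums over $h\le l<k$, the definitions give

$$
\begin{aligned}
E(k,h)&=\sum\nu_lr^l\Big(r^h-\frac{r^l+r^{l+1}}2\Big)+\sum\Big(r^{2l}a_{hl}-r^{h+l}(\nu_l-b_{hl})\Big),\\
E(h,k)&=\sum\nu_lr^l\Big(\frac{r^l+r^{l+1}}2-r^k\Big)+\sum\Big(-r^{2l}a_{kl}+r^{k+l}(\nu_l-b_{kl})\Big).
\end{aligned}
$$

In each line, the first sum has positive terms. Replace $\nu_l$ by $\nu$ and telescope, using $(1-r)r^l=r^l-r^{l+1}$. This shows that each first sum is at least $\nu\delta^2/(2(1-r))$.

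In the second sum for $E(h,k)$, all terms are nonnegative by (b) and (17). The term $l=k-1$ is at least $\nu r^{2k}$.

In the second sum for $E(k,h)$, each term with $l\le h+m$ is at least $(0.9-0.03)r^{2h}\ge0.8r^{2h}$, by (a). By (c) and (17), the later terms total at least $-(p/4+0.12m)r^{2h}$. If any later term is present, then so are all $m+1$ early terms, and

$$
0.8(m+1)-\frac{m+2}4-0.12m=0.43m+0.3>0.7 .
$$

So this sum is also at least $\nu r^{2k}$. We have shown that

$$
\min\{E(k,h),E(h,k)\}\ge\nu\Big(\frac{\delta^2}{2(1-r)}+r^{2k}\Big). \tag{20}
$$

On the other hand, $|v_i|\le2$ and (19) give

$$
|g_k-g_h|^2\le(2\delta+4r^k)^2\le20(\delta^2+r^{2k}),\qquad|x_k-x_h|^2\le\frac{3m\delta^2}{(1-r)^2}.
$$

Take $L=20/\nu$ and $\mu=\nu(1-r)/(12m)$. Then $L/\mu=Cm/(1-r)=\kappa$, and the right side of (16) is at most

$$
\nu\Big(\delta^2+r^{2k}+\frac{\delta^2}{4(1-r)}\Big).
$$

Since $1-r\le1/4$, (20) implies (16). Let $f\in\mathcal F_{\mu,L}$ be an interpolant.

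### 5.4 L-BFGS follows the trajectory

The first direction is a positive multiple of $-u_0$. Suppose the method has visited $x_0,\dots,x_k$ with $1\le k<M$, and put $W=P_{k-1}\cdots P_{i_k}$.

By (18), $g_k$ is orthogonal to every stored $s_l$. Hence $\Phi_l(H)g_k=P_lHg_k$ for every $H$ and every stored $l$, and so

$$
B_k(\theta_k)^{-1}g_k=Wg_k/\theta_k .
$$

Also by (18), $y_l^Tu_{l'}=0$ for $l<l'\le l+m$. For these indices $P_lu_{l'}=u_{l'}$, while $P_lu_l=0$. Therefore $Wu_k=u_k$, and $Wu_l=0$ for every stored $l$.

The definition of $I_k$ gives

$$
u_k=\frac{g_k}{|g_k|^2}+u_{k-1}-[\,k-m\text{ is an anchor}\,]\;u_{k-m}.
$$

Applying $W$ yields $Wg_k=|g_k|^2u_k$. So the search direction is a positive multiple of $-u_k$, whatever $\theta_k$ is.

For every $0\le k<M$ we have $g_{k+1}^Tu_k=0$. Since $f$ is strictly convex, the exact line search returns $x_{k+1}$. This completes the induction.

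The Wolfe conditions hold as claimed, because $g_{k+1}^Ts_k=0$, $-g_k^Ts_k=r^{2k}$, and $f_k-f_{k+1}\ge\frac12\nu r^{2k}=10^{-3}r^{2k}$.

Finally, $\min f\le f_M$ and $\nu\le\nu_l\le0.03$. Hence

$$
\frac{\Delta_N}{\Delta_0}\ge\frac{f_N-f_M}{f_0-f_M}\ge\frac{\nu}{0.03}\,(r^{2N}-r^{2M})\ge\frac{r^{2N}}{30}\ge\frac1{30}e^{-3(1-r)N}.
$$

Since $1-r=Cm/\kappa$, this proves Theorem 3. ∎

## 6. What remains open

The exponent of $\kappa$ is now determined under (A) and (F), and under (S) when $m=1$. Under (S) with $m\ge2$, we show only that it lies between $1$ and $3/2$. For (A) and (F), the upper and lower bounds differ by a factor of order $m^2$. Theorem 4 changes the step length used in [9], and its dependence on $\kappa$ is worse than that of stochastic gradient descent. We do not claim that it is sharp.
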